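\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{defin}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{ques}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\bv}{\mathbf{v}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}

\title[Isomorphisms of rational billiards]{The billiard flow in a rational polygon determines its unfolding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the billiard flows in two rational polygons are measurably isomorphic if and only if the polygons have the same area and isometric unfoldings. Likewise, the geodesic flows of two translation surfaces are measurably isomorphic if and only if the surfaces are isometric. No genericity assumption is made on the polygons or the surfaces. MSC classes: 37A35, 37C83, 37E35
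\end{abstract}
\maketitle

The isomorphism problem for a class of flows asks when a measurable change of coordinates carries one of them to another. For horocycle flows, Ratner \cite{Ra} proved that this happens only for geometric reasons. We solve the problem for billiards in rational polygons. Its symbolic counterpart is understood: the coding of a billiard essentially determines the table \cite{BT,DELS}. But a measurable isomorphism need not respect the coding, and the classical invariants are of little use. The directional flows of a rational billiard have zero entropy and are never mixing \cite{Ka}, and outside an explicit list of tables almost all of them are weakly mixing \cite{ACF}.

A polygon $P$ is \emph{rational} if the linear parts of the reflections in its sides generate a finite group $G_P\subset O(2)$. Its \emph{unfolding} $M_P$ is the translation surface glued from $|G_P|$ copies of $P$. Billiard and geodesic flows have unit speed and carry the normalized Liouville measure. We write $F_X$ for the vertical flow on a translation surface $X$, with the normalized area $\mu_X$, and $r_\theta$ for a rotation. The directional flows on $X$ are then the flows $F_{r_\theta X}$.

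\begin{defin}
Two probability preserving flows are \emph{isomorphic} if they are conjugate by a measure preserving bijection between invariant sets of full measure.
\end{defin}

\begin{ques}
Which rational polygons have isomorphic billiard flows? Which translation surfaces have isomorphic geodesic flows?
\end{ques}

\begin{thm}\label{thm:billiard}
The billiard flows in two rational polygons $P$ and $Q$ are isomorphic if and only if $\area(P)=\area(Q)$ and $M_P$ is isometric to $M_Q$.
\end{thm}

The polygons need not be congruent. Triangles of equal area with angles $(\frac\pi4,\frac{3\pi}8,\frac{3\pi}8)$ and $(\frac{3\pi}4,\frac\pi8,\frac\pi8)$ unfold to the same double octagon. Since changing the speed amounts to scaling the table, we obtain:

\begin{cor}
The billiard flow in a rational polygon is not isomorphic to the same flow run at any other positive speed.
\end{cor}

Theorem \ref{thm:billiard} rests on a statement about single directions. Put $D_c=\operatorname{diag}(c,1)$.

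\begin{thm}\label{thm:main}
For any two translation surfaces $M$ and $N$ there is a set $\Theta$ of angles, of full measure, such that for all $\theta,\phi\in\Theta$
$$F_{r_\theta M}\text{ is isomorphic to }F_{r_\phi N}\iff r_\theta M=D_{\pm1}r_\phi N .$$
That is, the flows are isomorphic exactly when an isometry from $M$ to $N$ takes one direction to the other.
\end{thm}

\begin{cor}\label{cor:geodesic}
The geodesic flows on the unit tangent bundles of two translation surfaces are isomorphic if and only if the surfaces are isometric.
\end{cor}

Some directions must be discarded, because a shear that fixes the vertical changes $X$ without changing $F_X$.

The closest earlier results concern almost every \emph{pair} of systems. Chaika \cite{Ch} proved that a given ergodic transformation is disjoint from almost every interval exchange. Chaika and Hubert \cite{CH} proved that on almost every surface the flows in almost every pair of directions are disjoint, and Chaika and Forni \cite{CF} proved that on every surface they have no common nonzero eigenvalue. Such results cannot exclude an isomorphism of billiard flows, which matches directions along the graph of a function, and so along a null set of pairs. Comparisons of a surface flow with its inverse or with its rescalings, for generic or typical flows, are made in \cite{BFR,BU}. Theorem \ref{thm:main} also shows that on every surface each isomorphism class of directional flows has measure zero, which was asked in \cite{CH}.

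\subsection{Organization of the paper}
Section \ref{sec:reduction} deduces Theorem \ref{thm:billiard} from Theorem \ref{thm:main}. In Section \ref{sec:criterion} we renormalize an isomorphism by the Teichm\"uller flow. We show that it converges to an affine covering along scales at which no orbit is nearly periodic. Theorem \ref{thm:sparse} says that most scales are of this kind; its proof is independent of the rest and is given in Appendix \ref{app:sparse}. It follows that two Teichm\"uller geodesics are close most of the time. In Section \ref{sec:proof} we show that they coincide, since otherwise the small differences between their return times would produce nearly periodic orbits at too many scales.

\section{Background}

General references are \cite{FM,MT}. We write $e(x)=e^{2\pi ix}$.

\subsection{Translation surfaces}
A translation surface is a compact connected Riemann surface with a nonzero holomorphic form $\omega$. Its area is not normalized, and $\Sigma$ is its set of zeros. Isomorphic surfaces are regarded as equal. For $A\in GL_2(\R)$ the surfaces $X$ and $AX$ have the same underlying set. Let
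$$g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\quad h_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\quad r_\theta=\begin{pmatrix}\cos\theta&\sin\theta\\-\sin\theta&\cos\theta\end{pmatrix}.$$
For $|\theta|<\pi/2$ we have $r_\theta=\hat h\,g_{\log\cos\theta}\,h_{\tan\theta}$ with $\hat h$ lower triangular unipotent. Hence $F_{r_\theta X}$ is a constant time change of $F_{h_{\tan\theta}X}$. As in \cite[Section 4]{CH}, we use this to pass between circles and horocycles.

A \emph{rectangle} is an immersed Euclidean rectangle with horizontal and vertical sides that contains no zero. Width zero is allowed. A horizontal segment \emph{flows freely} during an interval of time if it sweeps out a rectangle. An orbit is \emph{regular} if it meets no zero.

We call $X$ \emph{oblique} if no nonzero absolute or relative period of $\omega$ is real or purely imaginary. A period is then determined by its imaginary part, so $D_cX\neq X$ for $c\ne1$. The horizontal and vertical flows of an oblique surface are minimal. The first returns to a horizontal segment $I$, closed up along $I$, generate $H_1(X,\Z)$.

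By \cite{EM,EMM}, the closure of $SL_2(\R)X$ is the support of an ergodic affine probability measure $m_X$. We call $X$ \emph{generic} if $F_X$ is ergodic and $g_tX$ equidistributes for $m_X$ as $t\to\infty$. The sequence $g_{kL}X$ then also equidistributes for each $L>0$, because $g_L$ is ergodic. For every $X$, almost all $r_\theta X$ and almost all $h_sX$ are generic \cite{KMS,CE}.

A \emph{covering} is a holomorphic map $p:X\to Y$, possibly branched, with $p^*\omega_Y=\omega_X$. A surface is \emph{primitive} if it has genus at least $2$ and every covering from it is an isomorphism.

\begin{lem}[M\"oller {\cite[Theorem 2.6]{Mo}}, see also {\cite[Section 3]{AW}}]\label{lem:moller}
A surface $X$ covers a primitive surface $X_{\min}$ if and only if it does not cover a torus. Any two coverings from $X$ to primitive surfaces differ by an isomorphism of their targets.
\end{lem}

A primitive surface has no nontrivial translation automorphism. The surfaces of a stratum that are not primitive form a countable union of closed invariant sets, indexed by the degree of the covering. So if $X$ is primitive, then so is $m_X$-almost every surface.

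\subsection{Cohomology}\label{sec:cohomology}
Let $\langle\cdot,\cdot\rangle$ be the intersection form and $\|\cdot\|_X$ the Hodge norm on $H^1(X,\R)$. We have $\|w\|_{gX}\le\|g\|\|w\|_X$ for $g\in SL_2(\R)$. Write $w=w^T+w^\perp$, where $w^T$ lies in the span of $\re\omega$ and $\im\omega$ and $w^\perp$ is symplectically orthogonal to that span. This splitting does not change along an $SL_2(\R)$ orbit.

On $H^1(X,\Sigma;\C)$ we use the norm $|v|_X=\sup_\gamma|v(\gamma)|/|\omega(\gamma)|$ of \cite{AGY}, where $\gamma$ runs over saddle connections. It defines a metric on strata with $\dist(g_tX,g_tY)\le e^{2|t|}\dist(X,Y)$.

Let $H_0\subset H^1(X,\Sigma;\R)$ consist of the classes whose absolute part $w$ has $w^T=0$. For every $m_X$, the Lyapunov exponents of $g_t$ on $H_0$ lie in $(-1,1)$. This is Forni's theorem \cite{Fo}, since the purely relative exponents vanish. Oseledets' theorem gives two consequences.
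\begin{enumerate}
\item[(F1)] For $m_X$-almost every $X'$, a class $\xi\in H^1(X',\R)$ with $\liminf_{t\to\infty} e^t\|\xi\|_{g_tX'}<\infty$ is a multiple of $\re\omega$.
\item[(F2)] For some $\kappa\in(0,\frac12)$, the open set
$$U_L=\{X':|v|_{g_LX'}>e^{-(1-2\kappa)L}|v|_{X'}\text{ for all }v\in H_0\setminus\{0\}\}$$
satisfies $m_X(U_L)\to1$ as $L\to\infty$.
\end{enumerate}
We call a surface \emph{typical} if it is oblique, has ergodic vertical flow and satisfies the conclusion of (F1). Typical surfaces have full measure for every $m_X$.

\begin{lem}\label{lem:expand}
For every $X$ there is $\lambda\in(0,1)$ with the following property. Given $\epsilon>0$, there are $L\ge1$ with $e^{2L}\in\Z$, a number $\delta>0$, and a relatively compact open subset $U$ of the orbit closure with $m_X(U)>1-\epsilon$, such that for all $X'\in U$ and all $\eta\in H^1(X',\Z)$ with $0<\|\eta^\perp\|_{X'}\le\delta$,
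$$\operatorname{Leb}\{s\in[-1,1]:\|\eta^\perp\|_{g_Lh_sX'}<4e^{\lambda L}\|\eta^\perp\|_{X'}\}<\epsilon .$$
\end{lem}

\begin{proof}
We combine known results, following the reduction in \cite[Section 2]{ACF}. Project the tangent bundle of the orbit closure to absolute cohomology, and let $H'$ be the sum of the Galois conjugates of the image. It is defined over $\mathbb Q$ and contains $\re\omega$ and $\im\omega$ \cite[Theorem 1.5]{Wr}. Integer classes therefore form a lattice in $H^1/H'$. So over a compact subset of the smooth locus of the orbit closure, an integer class with small $\eta^\perp$ has $\eta^\perp\in\mathcal W=\{w\in H':w^T=0\}$.

The bundle $\mathcal W$ is a Hodge orthogonal sum of strongly irreducible bundles with positive top exponent \cite[Theorem 1.2]{EFW}, \cite[Corollary 1.7]{Fi}. For such a bundle, \cite[Proposition 3.1]{CF} gives $\lambda'>0$ with the following property. For each $\epsilon'>0$ and all large $L$, there is an open set of surfaces $X'$, of measure more than $1-\epsilon'$, on which each vector satisfies $\|w\|_{g_Lh_sX'}\ge e^{\lambda'L}\|w\|_{h_sX'}$ off a set of $s\in[-1,1]$ of measure less than $\epsilon'$. Apply this to the largest component of $\eta^\perp$. Constant factors are absorbed by taking $\lambda$ smaller than every $\lambda'$ and $L$ large.
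\end{proof}

\subsection{Joinings}\label{sec:joinings}
Let $F_X$ be ergodic, let $\psi$ be a factor map from $F_X$ to $F_Y$, and let $\nu=(\mathrm{id},\psi)_*\mu_X$ be its graph joining. Since $F^s_{g_tX}=F_X^{e^ts}$, the measure $\nu$ also joins $F_{g_tX}$ and $F_{g_tY}$. The triples consisting of two surfaces and a joining of their vertical flows form a locally compact metrizable space. It is proper over the product of the strata, and $g_t$ acts continuously on it.

Let $t_n\to\infty$, put $X_n=g_{t_n}X$ and $Y_n=g_{t_n}Y$, and suppose that
\begin{equation}\label{eq:limit}
(X_n,Y_n,\nu)\to(X',Y',\nu').
\end{equation}
Orbits in $X_n$ and $Y_n$ are parametrized by the time of $F_{X_n}$ and $F_{Y_n}$. However, $d$ always denotes the metric of the \emph{original} surface $X$ or $Y$. We say that two sequences of orbits $\alpha_n,\alpha'_n$ \emph{agree} on an interval $J$ if
$$\int_{J'}d(\alpha_n(s),\alpha'_n(s))\,ds\to0\quad\text{for every bounded interval }J'\subset J.$$
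Agreement is transitive. The vertical sides of rectangles of bounded width in $X_n$ or $Y_n$ agree, since the original width is $O(e^{-t_n})$. The next lemma uses Lusin's theorem as in \cite{Ra}.

\begin{lem}\label{lem:lusin}
There are sets $G_n\subset X$ with the following properties. Every point of $\operatorname{supp}\nu'$ is the limit of points $(x_n,\psi x_n)$ with $x_n\in G_n$. If two sequences of orbits visit $G_n$ at bounded times and agree on $J$, then their images under $\psi$ agree on $J$. If $\psi$ is invertible, the converse also holds for such orbits.
\end{lem}

\begin{proof}
Choose compact sets $C_k$ with $\mu_X(C_k)\to1$ on which $\psi$ is continuous, and injective if $\psi$ is invertible. The ergodic theorem and a diagonal argument give sets $G_n$ with $\mu_X(G_n)\to1$ such that, for every $k$ and every integer $R$, the proportion of $s\in[-R,R]$ with $F^s_{X_n}x\in C_k$ tends to $\mu_X(C_k)$ uniformly in $x\in G_n$. The first claim holds because $\mu_X(G_n)\to 1$. The others follow from the uniform continuity of $\psi|_{C_k}$ and of its inverse.
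\end{proof}

\section{Theorem \ref{thm:main} implies Theorem \ref{thm:billiard}}\label{sec:reduction}

\begin{proof}[Proof of Theorem \ref{thm:billiard} and Corollary \ref{cor:geodesic} assuming Theorem \ref{thm:main}]
The billiard flow in $P$ is isomorphic to the geodesic flow of $M_P$ restricted to the directions in a fundamental arc for $G_P$. By \cite{KMS}, its ergodic components are directional flows. An isomorphism induces a measure preserving bijection between the spaces of ergodic components, and almost every component is isomorphic to its image. So it yields $\theta,\phi\in\Theta$ with isomorphic flows, and $M_P$ is isometric to $M_Q$. The same argument on the whole circle proves Corollary \ref{cor:geodesic}.

Now assume that both unfoldings are isometric to one surface $M$. The derivatives of the isometries of $M$ form a finite group $\Gamma\subset O(2)$, which contains $G_P$ and $G_Q$. Let $T$ be the geodesic flow of $M$ restricted to a fundamental arc for $\Gamma$. The two billiard flows are disjoint unions of $[\Gamma:G_P]$ and $[\Gamma:G_Q]$ equally weighted copies of $T$. By Theorem \ref{thm:main} with $N=M$, the ergodic components of $T$ are pairwise non-isomorphic once a null set is removed. Hence the billiard flows are isomorphic exactly when the two indices are equal. Since $\area(M)=|G_P|\area(P)=|G_Q|\area(Q)$, this means that the polygons have equal areas.
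\end{proof}

\section{Covering criterion}\label{sec:criterion}

We now give a condition under which the limit in \eqref{eq:limit} is the graph of a covering. It is stated in terms of nearly periodic orbit segments.

\begin{defin}
A sequence $r_n\to\infty$ is a \emph{repetition sequence} for $Y$ if there are points $y_n$ and lengths $\ell_n$ with $\ell_n/r_n\to\infty$ and
$$\frac1{\ell_n}\int_0^{\ell_n}d(F_Y^{s+r_n}y_n,F_Y^sy_n)\,ds\to0 .$$
\end{defin}

\begin{defin}
A set $E\subset[0,\infty)$ satisfies \emph{condition $(*)$} for $Y$ if no repetition sequence has $\sup_n\dist(\log r_n,E)<\infty$. We call $Y$ \emph{sparse} if there are measurable sets of lower density arbitrarily close to $1$ that satisfy $(*)$.
\end{defin}

\begin{prop}\label{prop:criterion}
In the setting of \eqref{eq:limit}, assume that $\{t_n\}$ satisfies $(*)$ for $Y$, that $X'$ and $Y'$ are typical, that $Y'$ is primitive, and that $(X',Y',\nu')$ is forward recurrent under $g_t$. Then $\nu'$ is the graph joining of a covering $X'\to D_cY'$ for some $c\neq0$.
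\end{prop}

The proof uses two more terms. A number $\delta\ne0$ is a \emph{repeat of length $\ell$} if there are orbits $\beta_n$ in $Y_n$ and numbers $\delta_n\to\delta$ such that $\beta_n$ and $\beta_n(\cdot+\delta_n)$ agree on an interval of length $\ell$. A \emph{limit orbit} is a locally uniform limit $\beta:\R\to Y'$ of orbits in $Y_n$. It is a vertical path that meets the zeros at most once. Two limit orbits \emph{agree} on $J$ if the approximating orbits can be chosen to agree on $J$.

\begin{proof}
\noindent\textit{Step 1:} For each $A>0$ there is $\ell(A)$ such that no repeat $\delta$ with $|\delta|\le A$ has length $\ell(A)$.

If $\delta$ is a repeat of length $\ell$, then $k|\delta|$ is a repeat of length $\ell-k|\delta|$ for each positive integer $k<\ell/|\delta|$. If the claim failed, there would thus be arbitrarily long repeats in $[A,2A]$. A diagonal choice would give a repetition sequence comparable to a subsequence of $e^{t_n}$, contrary to $(*)$.

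\medskip
\noindent\textit{Step 2:} Limit orbits $\beta,\beta'$ that agree on $\R$ are equal.

Let $\Pi$ be the group of relative periods of $Y'$ and let $w_0=\int_{\beta(0)}^{\beta'(0)}\omega$ along some path. If $\re w_0\in\re\Pi$, choose $a\in\R$ with $w_0+ia\in\Pi$. Otherwise put $a=0$. Let $w=w_0+ia$. We study the ray $z(s)=(\beta(s),\beta'(s+a))$ for large $s$.

Cut $Y'$ into finitely many open embedded rectangles $R_i$ of height at most $\frac12$, each of which flows freely upward for time $\ell(1)+2|a|+3$. For large $s$, both coordinates of $z(s)$ avoid their vertical sides. Suppose $z(s_1),z(s_2)\in R_i\times R_j$. Let $u$ be the height of $\beta(s_1)$ above $\beta(s_2)$ in $R_i$, and let $u'$ be the corresponding number in $R_j$. On an interval of length $\ell(1)$, the orbits approximating consecutive terms of the list
$$\beta(s_2+u+\cdot),\quad\beta(s_1+\cdot),\quad\beta'(s_1+\cdot),\quad\beta'(s_2+u'+\cdot),\quad\beta(s_2+u'+\cdot)$$
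agree, provided the two heights are measured in $Y_n$. Step 1 forces $u=u'$. Close up the two coordinates of $z|_{[s_1,s_2]}$ inside $R_i$ and $R_j$. The periods of the resulting loops have equal imaginary parts, so they are equal. Therefore all visits of $z$ to $R_i\times R_j$ lie on the graph of one translation.

Let $\mathcal L$ be the integral curve of the form $\omega_1-\omega_2$ on $Y'\times Y'$ that contains the ray, normalized and given its intrinsic topology. It is a connected Riemann surface with the holomorphic form $\omega_1=\omega_2$. We have just shown that the ray is relatively compact in $\mathcal L$. Every zero on $\mathcal L$ has a coordinate in $\Sigma$, so the period of a saddle connection of $\mathcal L$ lies in $\Pi\cup(\Pi\pm w)$. By the choice of $a$, there is no vertical saddle connection on $\mathcal L$. There is no closed vertical leaf either.

The usual proof of minimality now shows that $\mathcal L$ is compact. Indeed, let $\Omega$ be the compact set of limit points of the ray. If $\Omega\neq\mathcal L$, some short open horizontal segment avoids $\Omega$ and has an endpoint in $\Omega$ that is not a zero. One of the two vertical rays from this endpoint meets no zero. Push the segment along that ray, and shorten it whenever it hits a zero. The strip swept out avoids $\Omega$ and its side lies in $\Omega$, so it never overlaps itself. Only finitely many zeros lie near $\Omega$, so the segment is shortened finitely often. We obtain a relatively compact strip of infinite area, which is absurd.

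The two projections $\mathcal L\to Y'$ are thus coverings, and they coincide by Lemma \ref{lem:moller}. So $\beta(s)=\beta'(s+a)$ for large $s$. If $a$ were nonzero it would be a repeat of every length, so $a=0$. In the same way $\beta=\beta'$ near $-\infty$. Each path meets the zeros at most once, so $\beta=\beta'$.

\medskip
\noindent\textit{Step 3:} There is $\ell$ such that, for all $h\geq 0$, regular limit orbits that agree on $[-h-\ell,h+\ell]$ are the vertical sides of a rectangle during $[-h,h]$.

Fix $\epsilon$ much smaller than $1$ and than the shortest saddle connection of $Y'$. By Step 2, compactness and a diagonal argument, there is $\ell_1$ such that limit orbits that agree on $[-\ell_1,\ell_1]$ are $\epsilon$-close in $Y'$ at time $0$. Take $\ell=\ell_1+\ell(1)+2$. Our orbits are then $\epsilon$-close for $|s|\le h+\ell(1)+2$. Orbits that pass on opposite sides of a zero leave along different separatrices and separate. So ours are parallel, with no zero between them, for $|s|\le h+\ell(1)+1$. A nonzero vertical offset between them would be a repeat excluded by Step 1.

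\medskip
\noindent\textit{Step 4:} The joining $\nu'$ is the graph of a map $\Psi:X'\to D_cY'$ that is a local translation off finitely many vertical segments.

Let $Z$ be the set of points of $\operatorname{supp}\nu'$ whose coordinates have regular orbits. It is invariant and has full measure. Take $(x,y),(x',y')\in Z$. By Lemma \ref{lem:lusin}, if the orbits of $x$ and $x'$ bound a rectangle during $J$, then the orbits of $y$ and $y'$ agree on $J$. In particular $x=x'$ implies $y=y'$, by Step 2. So $Z$ is the graph of an equivariant map $\Psi$, defined almost everywhere.

Let $I\subset X'$ be a closed horizontal segment that flows freely for $|s|\le\ell+1$. By Step 3, any two points of $\Psi(I)$ are joined by a horizontal segment. Thus a return of an orbit to $I$ after time $\tau$ gives a loop in $X'$ and a loop in $Y'$ whose periods both have imaginary part $\tau$. The first return loops generate homology. Hence for every $\gamma\in H_1(X',\Z)$ there is a period of $Y'$, necessarily unique, with imaginary part $\im\omega(\gamma)$. Call its real part $\xi(\gamma)$. This defines a nonzero class $\xi\in H^1(X',\R)$.

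By recurrence there are $m_k\to\infty$ with $g_{m_k}(X',Y',\nu')\to(X',Y',\nu')$. The segment $I$ and its first return loops persist on $g_{m_k}X'$ for large $k$. There they give generators $\gamma$ of homology with bounded length. Apply Step 3 on $Y'$ with $h=e^{m_k}$ to the images of the two ends of such a return. It shows that $e^{m_k}|\xi(\gamma)|$ is the width of a rectangle of height $2$ in $g_{m_k}Y'$. These widths are bounded, because $Y'$ has a zero and a minimal horizontal flow. So $\|\xi\|_{g_{m_k}X'}=O(e^{-m_k})$, and (F1) gives $\xi=c^{-1}\re\omega$ for some $c\neq0$.

Regard $\Psi$ as a map to $D_cY'$. On $I$, the difference between the horizontal coordinates of $\Psi x$ and $x$ is now invariant under the first return map. It is constant by ergodicity. So $\Psi|_I$ is a translation, and we obtain the claim by flowing $I$ until its first return.

\medskip
\noindent\textit{Step 5:} Conclusion.

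On $g_{m_k}X'$ the exceptional segments have length tending to $0$. A subsequence of the maps $\Psi:g_{m_k}X'\to D_cg_{m_k}Y'$ therefore converges, off a finite subset of $X'$, to a local translation. Its graph joining is $\nu'$, and it extends across the finite set to a covering.
\end{proof}

\begin{cor}\label{cor:limit}
Let $X,Y,W$ be generic surfaces, with $Y$ primitive and sparse, and let $\psi$ be a factor map from $F_X$ to $F_Y$. Every measurable set $S\subset[0,\infty)$ of positive upper density contains a sequence $t_n\to\infty$ for which the hypotheses of Proposition \ref{prop:criterion} hold and $g_{t_n}W$ converges to a typical surface. If $W$ is primitive, this limit can be taken primitive.
\end{cor}

\begin{proof}
Choose $E$ satisfying $(*)$ so that $S\cap E$ has positive upper density, attained along intervals $[0,T_i]$. The empirical measures of $t\mapsto(g_tX,g_tY,\nu,g_tW)$ on $[0,T_i]$ are tight. A limit $\mathbb P$ of them is $g_t$-invariant and has marginals $m_X,m_Y,m_W$. So $\mathbb P$-almost every point is recurrent and consists of typical surfaces, primitive where required. The set of limit points along $S\cap E$ has positive $\mathbb P$-measure, and so it contains such a point.
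\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Corollary \ref{cor:limit} will show that the Teichm\"uller geodesics of $r_\theta M_{\min}$ and $r_\phi N_{\min}$ are close most of the time. We first prove that if such geodesics are distinct, then their vertical periods often differ by an amount comparable to the distance between them.

\subsection{Nearby geodesics}
Let $X$ and $Y$ be primitive and put $c=\area(X)/\area(Y)$. Given $(\theta,\phi)$, let
$$X_t=g_tr_\theta X,\qquad Y^\pm_t=D_{\pm c}\,g_tr_\phi Y,\qquad V(t)=\max\bigl(0,-\log\min_\pm\dist(X_t,Y_t^\pm)\bigr).$$
Surfaces in different components of strata are at infinite distance. Either $X_0=Y_0^\pm$ for one of the signs, or $V$ is finite and $2$-Lipschitz. We call $(\theta,\phi)$ \emph{asymptotic} if $X_0$ is generic, $V$ is finite, and $\{V\le A\}$ has density zero for every $A$. When the nearer of $Y_t^\pm$ lies in a small period chart around $X_t$, we write its periods as $\omega+\bv_t$, where $\omega$ is the form of $X_t$.

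\begin{prop}\label{prop:neutral}
There are $L,C>0$ such that the following holds for almost every $\theta$. If $(\theta,\phi)$ is asymptotic and $E$ has lower density at least $\frac12$, then for a set of integers $k$ of positive lower density, $\bv_t$ is defined at $t=kL$ and
$$V(t)\le t/2,\qquad\dist(t-V(t),E)\le3L,\qquad|\langle\re\omega,\im\bv_t\rangle|\ge C^{-1}e^{-V(t)}.$$
\end{prop}

The null set of $\theta$ must not depend on $\phi$. For this reason we count pairs of directions and then project.

\begin{proof}
Take $\kappa$ from (F2), and put $\beta=\kappa/1000$ and $\epsilon=\beta^2/4$. Choose a compact set $\K$ whose interior has $m_X$-measure more than $1-\epsilon/4$ and whose surfaces have no nontrivial affine automorphism with derivative $D_{\pm1}$. Period charts of a fixed radius around points of $\K$ are then injective, and they contain at most one of $Y_t^\pm$. Until the last paragraph, constants $C$ depend on $\K$ and $c$ but not on $L$. We take $L$ large, with $b=e^{2L}\in\Z$ and $m_X(U_L)>1-\epsilon/4$, and we put $\tau=e^{-\beta L}$.

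Call $k$ \emph{good} if, for $t=kL$,
$$X_t\in\K\cap U_L,\qquad X_{t+L}\in\K,\qquad4L\le V(t)\le3t .$$
Otherwise $k$ is \emph{bad}. For an asymptotic pair and large $n$, at most $\epsilon n$ indices $k<n$ are bad. For good $k$ we have $|\bv_t|\asymp e^{-V(t)}$, and we write
$$\re\bv_t=a\re\omega+u,\qquad u\in\R\im\omega\oplus H_0 .$$
Since $X_t$ and $Y_t^\pm$ have the same area,
\begin{equation}\label{eq:area}
\langle\re\omega,\im\bv_t\rangle=-a\area(X)+O(|\bv_t|^2).
\end{equation}
A good index is \emph{expanding} if $|u|\ge\tau|\bv_t|$. It is \emph{neutral} if it is not expanding and $|a|\ge\tau|\bv_t|$. Otherwise it is \emph{contracting}. We have $\re\bv_{t+L}=e^L\re\bv_t$, so (F2) gives $|\bv_{t+L}|\ge C^{-1}\max(|a|,e^{2\kappa L}|u|)$. Hence
\begin{equation}\label{eq:drift}
V(t+L)-V(t)\le\begin{cases}-\kappa L&\text{if $k$ is expanding,}\\2\beta L&\text{if $k$ is neutral,}\\2L&\text{always.}\end{cases}
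\end{equation}

We claim that contracting indices are rare. A \emph{cell} of generation $k$ is a product of two arcs of the form $2\pi b^{-k}[j,j+1)$. It has $b^2$ children. Consider pairs $(\theta_1,\phi_1)$ and $(\theta_2,\phi_2)$ in one cell for which $k$ is good. After sorting such pairs into $C$ classes, we may assume that they have the same sign and that their four surfaces at time $t=kL$ lie in one chart. Put
$$\sigma=e^{2t}(\theta_2-\theta_1),\qquad\sigma'=\pm ce^{2t}(\phi_2-\phi_1).$$
We have $g_tr_{\theta_2-\theta_1}g_{-t}=h_\sigma+O(e^{-4t})$, and similarly for $\phi$. So the two displacements $\bv^1,\bv^2$ satisfy
\begin{equation}\label{eq:shear}
\re\bv^2=\re\bv^1+\sigma'\im\bv^1+(\sigma'-\sigma)\im\omega+O(e^{-4t}),
\end{equation}
where $\omega$ belongs to the first pair. This gives $|\sigma'-\sigma|\le Ce^{-4L}\le C/b$. So at most $Cb$ children contain a pair for which $k$ is good.

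Suppose that $k$ is contracting for both pairs, labelled so that $|\bv^2|\le|\bv^1|$. The two real parts in \eqref{eq:shear} are $O(\tau|\bv^1|)$. So is the error term, because $V(t)\le3t$ and $t\ge L$. Pair \eqref{eq:shear} with $\re\omega$ and use \eqref{eq:area} to get $\sigma'-\sigma=O(\tau|\bv^1|)$. Then $\sigma'\im\bv^1=O(\tau|\bv^1|)$. Since $|\im\bv^1|\ge|\bv^1|/2$, we find that $\sigma'$ and $\sigma$ are $O(\tau)$. So at most $C\tau b$ children contain a pair for which $k$ is contracting.

Now consider all pairs with at most $\epsilon n$ bad indices and at least $\beta n$ contracting indices below $n$. Summing over the $4^n$ sequences of types, we cover them by at most
$$(4C)^nb^{n+\epsilon n}\tau^{\beta n}=b^n\bigl(4Ce^{-\beta^2L/2}\bigr)^n$$
cells of generation $n$. For large $L$, the measures of the projections of these sets to the $\theta$ circle are summable in $n$. By the Borel--Cantelli lemma, for almost every $\theta$, every asymptotic pair $(\theta,\phi)$ has fewer than $\beta n$ contracting indices below $n$ once $n$ is large.

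Fix such a pair, and let $n_e$ count the expanding indices below $n$. By \eqref{eq:drift},
$$0\le V(nL)\le7\beta Ln-\kappa Ln_e$$
for large $n$. So $V(nL)\le nL/100$, and at most $n/100$ indices below $n$ fail to be neutral. The map $t\mapsto t-V(t)$ is $3$-Lipschitz. The image of $[0,nL]$ contains $[0,0.99nL]$, which meets $E$ in measure at least $0.45nL$. Each block $[kL,(k+1)L]$ has an image of length at most $3L$. So at least $n/10$ neutral blocks have an image that meets $E$. At a neutral index, \eqref{eq:area} gives the last inequality of the proposition, with a constant that depends on $L$.
\end{proof}

\subsection{Primitive quotients}
We need the next theorem, which is proved in Appendix \ref{app:sparse}.

\begin{thm}\label{thm:sparse}
If $Y$ has genus at least $2$, then $r_\phi Y$ is sparse for almost every $\phi$.
\end{thm}

\begin{prop}\label{prop:min}
Suppose that $N$ does not cover a torus. There is a set $\Theta$ of full measure with the following property. If $\theta,\phi\in\Theta$ and $F_{r_\theta M}$ is isomorphic to $F_{r_\phi N}$, then $M$ does not cover a torus and $r_\theta M_{\min}=D_{\pm1}r_\phi N_{\min}$.
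\end{prop}

\begin{proof}
Let $Y=N_{\min}$. We may assume that all the rotated surfaces below are generic and that $r_\phi Y$ is sparse. The isomorphism gives a factor map $\psi$ from $F_{r_\theta M}$ to $F_{r_\phi Y}$. By Corollary \ref{cor:limit}, some surface in the orbit closure of $M$ covers a primitive surface. The orbit closure of a torus cover consists of torus covers, so $M$ is not one, by Lemma \ref{lem:moller}. Let $\pi:M\to X=M_{\min}$ be the covering.

Apply Corollary \ref{cor:limit} to $\psi$ with $W=r_\theta X$. Along a subsequence of the resulting $t_n$, the map $\pi$ converges to a covering $\pi':M'\to X'$, and the graph joining of $\psi$ converges to that of a covering $\Psi:M'\to D_{c'}Y'$. Both targets are primitive, so Lemma \ref{lem:moller} identifies them and gives $\Psi=\pi'$. Comparing areas gives $c'=\pm c$, and so $V(t_n)\to\infty$. The set $S$ in the corollary was arbitrary, so $\{V\le A\}$ has density zero for every $A$.

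Suppose that $V$ is finite. Then $(\theta,\phi)$ is asymptotic. We may assume that Proposition \ref{prop:neutral} applies to $\theta$, and we use it with a set $E$ that satisfies $(*)$ for $r_\phi Y$. Repeat the previous paragraph, taking for $S$ the union of the blocks $[kL,(k+1)L]$ that it provides. After passing to a subsequence, we may move each $t_n$ to the start of its block without affecting the conclusions. Then $X_{t_n}$ and the nearer of $Y^\pm_{t_n}$ lie in a chart around $X'$, and the absolute part of $\im\bv_{t_n}$ has norm comparable to $e^{-V(t_n)}$.

Let $I\subset M'$ be a horizontal segment that flows freely for $|s|\le1$. The images under $\pi'$ of its first return loops span $H_1(X',\R)$. Along a subsequence, one of these loops $\gamma$ therefore satisfies
$$|\delta_n|\asymp e^{-V(t_n)}\to0,\qquad\text{where }\delta_n=\im\bv_{t_n}(\pi'\gamma).$$
Choose a point $x$ inside $I$ with regular orbit and first return loop $\gamma$. Choose $x_n\in G_n$ with $(x_n,\psi x_n)\to(x,\pi'x)$. Let $\alpha_n$ and $\beta_n$ be the renormalized orbits of $x_n$ and $\psi x_n$, and let $\tau_n$ be the imaginary part of the period of $\gamma$ on $g_{t_n}r_\theta M$.

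The orbits $\alpha_n$ and $\alpha_n(\cdot+\tau_n)$ bound a rectangle during $[0,1]$. By Lemma \ref{lem:lusin}, $\beta_n$ agrees with $\beta_n(\cdot+\tau_n)$ there. On the other hand, $\beta_n$ follows the loop $\pi'\gamma$, whose period on $Y^\pm_{t_n}$ has imaginary part $\tau_n+\delta_n$. The segment $\pi'(I)$ also flows freely for $|s|\le1$. So $\beta_n$ agrees with $\beta_n(\cdot+\tau_n+\delta_n)$ on $[0,1]$ as well. It follows that $r_n=|\delta_n|e^{t_n}$ is a repetition sequence for $r_\phi Y$, with $\ell_n=e^{t_n}$. But $\log r_n=t_n-V(t_n)+O(1)$ stays within bounded distance of $E$. This contradicts $(*)$.

Therefore $r_\theta X=D_{\pm c}r_\phi Y$. The matrix $A=r_{-\theta}D_{\pm c}r_\phi$ takes the periods of $Y$ to those of $X$, so it lies in a countable set. If $c\neq1$, then $AA^T$ determines $\theta$ modulo $\pi$. Removing countably many $\theta$ leaves only the case $c=1$.
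\end{proof}

\subsection{Completion of the proof}
We still have to treat torus covers, and to pass from a common quotient to the surfaces themselves.

\begin{lem}\label{lem:torus}
Let $M$ and $N$ cover tori. For almost every $\theta$ and every $\phi$, if $F_{r_\theta M}$ is isomorphic to $F_{r_\phi N}$, then for one of the signs $r_\theta M$ and $D_{\pm1}r_\phi N$ cover a common torus.
\end{lem}

\begin{proof}
Take coverings $\pi_M:M\to\C/\Lambda$, of degree $q$, and $\pi_N:N\to\C/\Lambda'$. Let $v,v'$ be the unit vectors of the two flows and let $\psi$ be the isomorphism. The map
$$u(z)=\sum_{\pi_M(x)=z}\pi_N\psi(x)\in\C/\Lambda'$$
satisfies $u(z+sv)=u(z)+qsv'$. Eigenfunctions of an ergodic linear flow are multiples of characters, so $u$ is affine. Its linear part is $qA$, where $Av=v'$ and $qA\Lambda\subset\Lambda'$. Only countably many matrices satisfy this inclusion. A matrix that is not orthogonal preserves the length of at most four unit vectors. So for almost every $\theta$ the matrix $A$ is orthogonal, and $\Lambda+A^{-1}\Lambda'$ is a lattice. Finally, $r_\theta A^{-1}r_{-\phi}$ is orthogonal and fixes the vertical vector, so it is $D_{\pm1}$.
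\end{proof}

\begin{prop}\label{prop:lift}
Suppose that $M$ and $N$ cover a surface $B$ that is primitive or a torus. For almost every $\theta$, if $F_{r_\theta M}$ is isomorphic to $F_{r_\theta N}$, then $M=N$.
\end{prop}

\begin{proof}
Let $\pi_M,\pi_N$ be the coverings and let $\Sigma_M,\Sigma_N\subset B$ be their sets of branch values. Choose a finite set $\Sigma_0\subset B$ of even cardinality that contains $\Sigma_M$, $\Sigma_N$ and the zeros. If $B$ is a torus, include also $0$ and $\Sigma_N-\Sigma_M$. Let $W$ be a double cover of $B$ branched exactly over $\Sigma_0$. We rotate all surfaces by $r_\theta$ and drop it from the notation. We may assume that they are generic, and that $B$ is sparse if it is primitive. Let $\psi$ be the isomorphism.

Choose $t_n\to\infty$ so that $g_{t_n}W$ converges to an oblique surface. If $B$ is primitive, do so by applying Corollary \ref{cor:limit} to $\pi_N\psi$. Along a subsequence, $(g_{t_n}B,\Sigma_0)\to(B',\Sigma_0')$ with no collision of marked points. The renormalized covers converge to covers $M',N'$ of $B'$ with minimal vertical flows, and the graph joining of $\psi$ converges to a joining $\nu'$. Choose a $\nu'$-typical point $(x,y)$, so that the projections of its orbits $\alpha,\beta$ avoid $\Sigma_0'$. Let $\alpha_n$ and $\beta_n=\psi\alpha_n$ approximate them as in Lemma \ref{lem:lusin}.

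We claim that there are $w_n\to w$ such that, on any bounded interval and for large $n$,
\begin{equation}\label{eq:base}
\pi_N\beta_n(s)=\pi_M\alpha_n(s)+w_n .
\end{equation}
If $B$ is a torus, this holds along a subsequence because $\pi_N\psi-\pi_M$ is invariant, and hence constant. If $B$ is primitive, the limit of $\pi_N\psi$ is a covering $M'\to D_cB'$. By Lemma \ref{lem:moller} and obliqueness, $c=1$ and this covering is the limit of $\pi_M$. The two projected orbits then have the same regular limit, which gives \eqref{eq:base} with $w=0$.

Take a point of $M'$ whose image $z\in B'$ satisfies $z,z+w\notin\Sigma_0'$, and a small square $R$ around it. Suppose $\alpha(s_1),\alpha(s_2)\in R$. Adjust $s_2$ to $s_{2,n}$ so that $\alpha_n(s_1)$ and $\alpha_n(s_{2,n})$ lie on one horizontal segment of $R$. By Lemma \ref{lem:lusin}, $\beta_n(s_1+\cdot)$ and $\beta_n(s_{2,n}+\cdot)$ agree on a short interval. By \eqref{eq:base}, their projections bound a rectangle. Sliding one of them horizontally gives two orbits that agree and have the same projection to $B$. They must be equal for large $n$. Indeed, distinct points of a fiber of $\pi_N$ are a definite distance apart outside a small neighborhood of $\Sigma_0$, and a long orbit segment of $B$ spends most of its time outside that neighborhood. So $\beta(s_1)$ and $\beta(s_2)$ lie in the same sheet of $N'\to B'$.

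Since $\alpha$ is dense, the map $\alpha(s)\mapsto\beta(s)$ extends to a local translation off a finite set, and then to a covering $M'\to N'$. Exchanging the roles of $M$ and $N$ gives its inverse. We have found an isomorphism $M'\to N'$ over the translation by $w$.

We may arrange that $w=0$ in the torus case too. If the covers are unbranched, compose with a translation of $N'$. Otherwise, translation by $w$ matches each $p\in\Sigma_M$ with some $p'\in\Sigma_N$ in the limit. The differences $p'-p$ belong to $\Sigma_0$ and all converge to $w$, so they are one point $w_0$. Replace $\pi_M$ by $\pi_M+w_0$.

The two limit covers now have conjugate monodromy. For large $n$, these are the monodromies of $\pi_M$ and $\pi_N$, under a homeomorphism from $(g_{t_n}B,\Sigma_0)$ to $(B',\Sigma'_0)$. Hence $M=N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The matrix $D_{-1}$ does not change the vertical flow, which gives one implication. For the other, apply Lemma \ref{lem:torus} if both surfaces cover tori. Otherwise apply Proposition \ref{prop:min}, after exchanging $M$ and $N$ if needed. For $\theta$ and $\phi$ in a set of full measure, isomorphism of the flows implies that $M$ and $AN$ cover a common torus or primitive surface, where $A=r_{-\theta}D_{\pm1}r_\phi$. Such a matrix takes the rational span of the absolute periods of $N$ to that of $M$. So it lies in a countable set that depends only on $M$ and $N$. Remove the null sets given by Proposition \ref{prop:lift} for all these pairs $M,AN$. Since $F_{r_\theta AN}=F_{r_\phi N}$, we conclude that $M=AN$.
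\end{proof}

\appendix
\section{Proof of Theorem \ref{thm:sparse}}\label{app:sparse}

A repetition forces every Lipschitz function to be nearly a sum of plane waves whose periods are almost integers. This is a variant of Veech's criterion for eigenvalues \cite{Ve}. We choose a function orthogonal to all plane waves and show that it rarely gains much weight on these waves under renormalization. The last step is a drift argument in the spirit of \cite{EMa}.

Fix a zero $p$ of $Y$. On a small ball around $p$, the map $x\mapsto\int_p^x\omega$ is at least two to one. Choose a real Lipschitz function $f$ supported in this ball, with $\|f\|_2=1$ and with sum zero on each fiber of that map.

For $X\in SL_2(\R)Y$, choose paths $p^X_x$ from $p$ to the points $x$. When $X$ lies in a given compact set, we choose them of bounded length and so that $x\mapsto\int_{p_x^X}\omega$ is a translation on each of a bounded number of polygons. For $X=Y$ we take radial paths on the support of $f$. For $\eta\in H^1(Y,\Z)$, regard $\eta^T$ as a form with constant coefficients and put
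$$e^X_\eta(x)=e\Bigl(\int_{p^X_x}\eta^T\Bigr),\qquad c^X_\eta=\int f\,\overline{e^X_\eta}\,d\mu_Y .$$
Then $c_\eta^Y=0$ for all $\eta$. Every loop $\gamma$ satisfies
\begin{equation}\label{eq:loop}
e(\eta^T(\gamma))=e(-\eta^\perp(\gamma)).
\end{equation}
In particular, if $\eta^\perp=0$, then $e^X_\eta$ does not depend on the paths, and $c^X_\eta=0$ for all $X$.

We use the perturbation device of Duffin and Eachus \cite{DE}. Suppose that functions $e_j$ satisfy $\|\sum a_je_j\|_2\le B\|a\|$ for all $a\in\ell^2$. Let $w_j\in\R^m$ have coordinates bounded by $\delta$, and let $\gamma:Y\to\R^m$ be measurable with coordinates bounded by $R$. Expanding the exponential in monomials gives
\begin{equation}\label{eq:perturb}
\Bigl\|\sum_j a_je_j\cdot\bigl(e(w_j\cdot\gamma)-1\bigr)\Bigr\|_2\le B\,(e^{2\pi m\delta R}-1)\|a\| .
\end{equation}

\begin{lem}\label{lem:bessel}
For every compact set $\K$ there is $C$ with the following property. Let $X$ and $gX$ lie in $\K\cap SL_2(\R)Y$, let $\delta\le1/(C\|g\|)$, and let sums run over the $\eta$ with $\|\eta^\perp\|_X\le\delta$. Then
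$$\Bigl\|\sum a_\eta e_\eta^X\Bigr\|_2\le2\|a\|,\qquad\sum|c_\eta^X|^2\le4,\qquad\Bigl(\sum|c^{gX}_\eta-c^X_\eta|^2\Bigr)^{1/2}\le C\|g\|\delta .$$
\end{lem}

\begin{proof}
Nonzero integer classes have Hodge norm bounded below on $\K$. So for small $\delta$, the coefficient vectors $k_\eta\in\R^2$ of the forms $\eta^T$ on $X$ are uniformly separated. By the large sieve inequality, the mean of $|\sum a_\eta e(k_\eta\cdot v)|^2$ over $v\in[-R,R]^2$ is at most $(1+C/R)^2\|a\|^2$. Applying this to each polygon gives the first bound with some constant $B=B(\K)$ in place of $2$.

To improve the constant, let $T_v$ move each point along the straight segment with holonomy $v\in[-R,R]^2$. This map preserves area. By \eqref{eq:loop},
$$e^X_\eta(T_vx)=e(k_\eta\cdot v)\,e^X_\eta(x)\,e(\eta^\perp(\gamma_x))$$
for a loop $\gamma_x$ of length at most $C+2R$. So \eqref{eq:perturb} gives
$$\Bigl\|\sum a_\eta e^X_\eta\Bigr\|_2\le\Bigl\|\sum a_\eta e(k_\eta\cdot v)e^X_\eta\Bigr\|_2+O_R(\delta)\|a\| .$$
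Take the quadratic mean in $v$ and apply the large sieve at each $x$. The right side becomes at most $(1+C/R+O_R(\delta))\|a\|$. Choosing $R$ large and then $\delta$ small proves the first bound. The second is dual to it.

Finally, $p_x^X$ and $p_x^{gX}$ form a loop of length $O(\|g\|)$ in $X$. The third bound follows from \eqref{eq:loop}, \eqref{eq:perturb} and duality.
\end{proof}

\begin{lem}\label{lem:waves}
Suppose that $Y_n=g_{t_n}h_sY$ converges to an oblique surface $Y'$, and that $h_sY$ has a repetition sequence $r_n\asymp e^{t_n}$. Let $Z_n=A_nY_n$ with $A_n$ bounded in $SL_2(\R)$. Then for every $\delta>0$,
$$\liminf_{n\to\infty}\sum_{\|\eta^\perp\|_{Z_n}\le\delta}|c_\eta^{Z_n}|^2\ge\|f\|_\infty^{-2}.$$
\end{lem}

\begin{proof}
We may assume that $\rho_n=r_ne^{-t_n}$ converges to $\rho>0$. By shortening the repeating segments, we find vertical segments of $Y_n$ with lengths tending to infinity, along which the integral of $|f\circ F_{Y_n}^{\rho_n}-f|$ tends to $0$. The vertical flow of $Y'$ is minimal. So, for large $n$, these segments cross from bottom to top the copy in $Y_n$ of any given rectangle of positive width in $Y'$. Moreover, $f$ varies by $o(1)$ along horizontal segments of bounded length in $Y_n$.

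Remove from $Y'$ the downward separatrix segments of length $2\rho+1$ issuing from the zeros, and call the rest $Y^\circ$. The removed set is a disjoint union of trees. So $Y^\circ$ is connected and its loops generate $H_1(Y',\Z)$. For $x$ in a compact subset of $Y^\circ$, define $P_n(x)\in L^2(\R/\Z)$ by
$$P_n(x)(u)=f(F_{Y_n}^{\rho_nu}x),\qquad0\le u<1 .$$
By the previous paragraph, the following holds up to errors $o(1)$. A short horizontal move of $x$ leaves $P_n(x)$ unchanged, and a short vertical move by $a$ translates it by $a/\rho_n$.

Fix $x_0\in Y^\circ$. Let $a_j=a_j(n)$ be the Fourier coefficients of $P_n(x_0)$, so that $\|a\|\le\|f\|_\infty$. Put $\zeta_j=(j/\rho_n)\im\omega_{Y_n}$. Going around any fixed loop $\gamma$ in $Y^\circ$ gives
$$\sum_j|a_j|^2\,|e(\zeta_j(\gamma))-1|^2\to0 .$$
Apply this to generators of homology. After discarding coefficients of total $\ell^2$ norm $o(1)$, every remaining $\zeta_j$ is within $o(1)$ of an integer class $\eta_j$, uniformly in $j$. These classes are distinct, and both $\eta_j^\perp$ and $\zeta_j-\eta_j^T$ are $o(1)$.

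Let $K\subset Y^\circ$ be a finite union of small closed rectangles. Join $x_0$ to the points $x\in K$ by paths $q_x$ of bounded length in a compact part of $Y^\circ$. In $L^2(K)$,
$$f=\sum_j a_j\,e\Bigl(\int_{q_x}\zeta_j\Bigr)+o(1)=\sum_ja_j\,\overline{e^{Z_n}_{\eta_j}(x_0)}\;e^{Z_n}_{\eta_j}+o(1).$$
The first equality follows from Parseval's identity on vertical segments. The second follows from \eqref{eq:loop}, \eqref{eq:perturb} and Lemma \ref{lem:bessel}. Taking the inner product with $f1_K$ and using Lemma \ref{lem:bessel} off $K$, we get
$$\|f1_K\|_2^2\le\|f\|_\infty\Bigl(\sum_j|c_{\eta_j}^{Z_n}|^2\Bigr)^{1/2}+2\|f\|_\infty\|f1_{K^c}\|_2+o(1).$$
Now let $K$ exhaust $Y^\circ$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sparse}]
Sparseness is unaffected by a constant time change or a bi-Lipschitz change of metric. We may also replace $Y$ by $\pm h_jY$ with $j\in\Z$. So it is enough to show that $h_sY$ is sparse for almost every $s\in[0,1)$.

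Fix $\epsilon>0$ and take $\lambda,L,U$ from Lemma \ref{lem:expand}. Let $\K$ be a compact set containing $Y$ and $h_{[-1,0]}U$. Put
$$b=e^{2L},\qquad s_k=b^{-k}\lfloor b^ks\rfloor,\qquad Z_k=g_{kL}h_{s_k}Y .$$
Then $g_{kL}h_sY=h_\sigma Z_k$, where $\sigma$ is uniform on $[0,1)$ given $s_k$. Call $k$ \emph{good} if $Z_k\in h_{[-1,0]}U$, and \emph{bad} otherwise. For almost every $s$, the bad indices have upper density at most $\epsilon$.

We ignore the classes with $\eta^\perp=0$, since their coefficients vanish. Write $c_\eta(k)=c_\eta^{Z_k}$ and $u_\eta(k)=-\log\|\eta^\perp\|_{Z_k}$. Let $H$ be a large constant, depending on all the choices made so far. For $k$ good or $k=0$, define
$$\Phi_k=\sum_\eta(u_\eta(k)-H)_+\,|c_\eta(k)|^2,\qquad q_k=\sum_{u_\eta(k)\ge H+L}|c_\eta(k)|^2\le4 .$$
Our choice of $f$ gives $\Phi_0=0$.

Let $k<k'$ be consecutive such indices and put $\Delta=2(k'-k)L$. Then $Z_{k'}=gZ_k$ with $\|g\|\le e^\Delta$, and so $|u_\eta(k')-u_\eta(k)|\le\Delta$. By Lemma \ref{lem:bessel},
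$$\Phi_{k'}\le4\Delta+\sum_\eta(u_\eta(k')-H-\Delta)_+\,|c_\eta(k')|^2 .$$
Split this sum according to the integer part $j$ of $u_\eta(k')-H-\Delta$. The same lemma shows that replacing $c_\eta(k')$ by $c_\eta(k)$ changes it by at most $C\sum_{j\geq0}(j+1)e^{-H-j}$. This is less than $\epsilon$ for large $H$. Hence
\begin{equation}\label{eq:gap}
\Phi_{k'}\le\Phi_k+8(k'-k)L+\epsilon .
\end{equation}
In particular every $\Phi_k$ is finite.

For good $k$, let $R_k$ be the sum of $|c_\eta(k)|^2$ over the classes with
$$u_\eta(k)\ge H-2L\quad\text{and}\quad u_\eta(k+1)>u_\eta(k)-\lambda L .$$
Put $R_k=0$ for bad $k$. Then $R_k\le4$, and $R_k$ depends only on $s_{k+1}$. Since $\|h_\sigma\|\le2$ for $|\sigma|\le1$, Lemma \ref{lem:expand} bounds the conditional expectation of $R_k$ given $s_k$ by $4\epsilon$. The strong law for bounded martingale differences gives $\limsup\frac1n\sum_{k<n}R_k\le4\epsilon$ for almost every $s$.

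Suppose that $k$ and $k+1$ are both good. For large $H$, we may replace $c_\eta(k+1)$ by $c_\eta(k)$ directly in $\Phi_{k+1}$, at a cost of at most $\epsilon$. The weight of a class counted in $R_k$ grows by at most $2L$. No other weight grows, and the weights of the other classes counted in $q_k$ fall by at least $\lambda L$. Thus
\begin{equation}\label{eq:step}
\Phi_{k+1}\le\Phi_k-\lambda Lq_k+3LR_k+\epsilon .
\end{equation}
Sum \eqref{eq:step} over adjacent good indices and \eqref{eq:gap} over the gaps. Since $\Phi_k\ge0$, we obtain for almost every $s$
$$\limsup_{n\to\infty}\frac1n\sum_{k<n,\ k\text{ good}}q_k\le\frac{33\,\epsilon}\lambda .$$
So the good $k$ with $q_k<\frac12\|f\|_\infty^{-2}$ have lower density $1-O(\epsilon)$, with a constant independent of $\epsilon$.

Choose a compact set of oblique surfaces with $m_Y$-measure more than $1-\epsilon$. By equidistribution, the distance from $g_{kL}h_sY$ to this set tends to $0$ along a set of $k$ of lower density at least $1-\epsilon$. Let $E$ be the union of the intervals $[kL,(k+1)L)$ over the $k$ that lie in both sets of indices. Its lower density is $1-O(\epsilon)$. If $E$ failed $(*)$, a subsequence would contradict Lemma \ref{lem:waves} with $\delta=e^{-H-L}$. Letting $\epsilon$ tend to $0$ along a sequence finishes the proof.
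\end{proof}

\section{Open questions}

\begin{ques}
Which irrational polygons have isomorphic billiard flows?
\end{ques}

According to the recent preprint \cite{OAI}, all irrational triangles have weakly mixing flows. Our proof does not reach them, since it needs a finite dimensional moduli space.

\begin{ques}
Let $M$ and $N$ be primitive, non-isometric, and weakly mixing in almost every direction. Is there a set $\Theta$ of full measure such that $F_{r_\theta M}$ and $F_{r_\phi N}$ are disjoint for all $\theta,\phi\in\Theta$?
\end{ques}

A general joining gives only a correlation between orbits, in place of the agreement in Lemma \ref{lem:lusin}. Correlation is not transitive, and Proposition \ref{prop:criterion} uses transitivity throughout.

\begin{ques}
Can the complement of $\Theta$ in Theorem \ref{thm:main} be chosen to have Hausdorff dimension less than $1$?
\end{ques}

\end{document}
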